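\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\kk}{\mathbf k}
\newcommand{\PP}{\mathfrak P}
\newcommand{\ov}{\overline}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\half}{\tfrac12}

\title{Square roots of central Hecke $L$-values over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Extending results known for CM fields to all totally imaginary fields, we obtain square roots of central values of conjugate self-dual Hecke $L$-functions from the higher cohomology of line bundles on abelian varieties. We show that at odd ordinary primes these square roots are interpolated by a $p$-adic measure.
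\end{abstract}
\maketitle

\section*{Introduction}

The central value of a symplectic $L$-function, divided by a period, is expected to be a square up to elementary factors. This paper is about algebraic Hecke characters of a number field $L$ that are conjugate self-dual over a subfield $M$ of index $2$. For $L=\Q(\sqrt{-7})$ the squares were found numerically by Gross and Zagier \cite{GZ}, and Koblitz \cite{Ko} raised the problem of interpolating their square roots $p$-adically. For imaginary quadratic fields Rodriguez Villegas and Zagier \cite{RV}, \cite{RVZ} expressed such square roots through theta functions, and their $p$-adic behaviour was studied by Sofer \cite{So} and Finis \cite{Fi}. Yang \cite{Y} obtained formulas of this kind for CM fields.

The arithmetic content of these formulas depends on $M$ being totally real. If $M$ has a complex place, the finite sum of CM values of a theta function is replaced by an integral over a real torus. For such fields even the algebraicity and the interpolation of the $L$-values themselves were proved in general only recently, by Kings and Sprang \cite{KS1} (see \cite{Co}, \cite{BCG} for earlier cases, and \cite{Kuf}, \cite{KS2} for refinements). Their Eisenstein classes compute the $L$-value and not its square root.

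We solve the interpolation problem for square roots over an arbitrary field $M$: at every odd ordinary prime the anticyclotomic $p$-adic $L$-function is a square, up to a constant and a group element (Theorem \ref{main1}). When the infinity type comes from an imaginary quadratic field, we also prove that each normalized central value has even valuation outside an explicit finite set of primes, whether these are ordinary or not (Theorem \ref{main2}).

The geometric object behind both theorems is a line bundle on an abelian variety of dimension $[M:\Q]$. Its cohomology lies in degree $q$, the number of complex places of $M$, and it is preserved by a group of units of rank exactly $q$. Because of this coincidence an invariant cohomology class has a Taylor expansion at the origin, well defined modulo the action of the units. We show that the theta integrals are coefficients of such expansions.

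The use of coherent cohomology equivariant under units is taken from \cite{KS1}, where it is applied to the Poincar\'e bundle. The cocycle in section \ref{dol-sec} is of the kind introduced by Kudla and Millson \cite{KM}; see also \cite{Z} for theta classes of indefinite line bundles. The trivialization on the formal group follows the theory of $p$-adic theta functions \cite{N}, \cite{BK}.

\medskip\noindent
{\it Notation.} We fix embeddings of $\ov\Q$ into $\C$ and $\C_p$. We denote by $\A$, $\A_f$ and $\A_f^p$ the adeles of $M$, the finite adeles, and the finite adeles prime to $p$. The discriminant of $M$ is $d_M$. Hecke $L$-functions have no archimedean factors, and a superscript lists further omitted Euler factors. Tate's local factor is $\gamma(s,\mu,\psi)=\epsilon(s,\mu,\psi)L(1-s,\mu^{-1})/L(s,\mu)$. A {\it $p$-unit} is an algebraic number that is a unit at all places above $p$. We write $x\sim y$ if $x/y$ is a $p$-unit.

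\section{Definitions and results}

\subsection{Self-dual Hecke characters}

Let $K$ be a CM field with maximal real subfield $K^+$. Let $M\supset K^+$ be a number field such that $L=M\otimes_{K^+}K$ is a field. Suppose that $M$ has $r$ real and $q$ complex places, and set $n=r+2q$. We denote by $x\mapsto\bar x$ the involution of $L/M$ and by $\kappa$ the corresponding quadratic character of $\A^\times$.

Fix a CM type $\Sigma$ of $K$. The letter $\tau$ always runs over the $n$ embeddings of $L$ whose restriction to $K$ lies in $\Sigma$. They correspond bijectively to the archimedean places of $L$, and also to the embeddings of $M$. For $k\in\Z_{\ge0}^\Sigma$ we set
$$k_\tau=k_{\tau|K},\qquad |k|=\sum_\tau k_\tau,\qquad k!=\prod_\tau k_\tau!,\qquad x^k=\prod_\tau x_\tau^{k_\tau}.$$

\begin{defi}
A unitary Hecke character $\chi$ of $L$ is {\it self-dual of type $k$} if $\chi|_{\A^\times}=\kappa$ and $\chi_\tau(z)=(|z|/z)^{2k_\tau+1}$ for all $\tau$.
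\end{defi}

This covers every quadratic extension $L/M$ of number fields and every $\chi$ extending $\kappa$ for which $\chi|\cdot|^{1/2}$ is algebraic: one takes for $K$ the smallest subfield from which the infinity type is induced. Note that $L(s,\chi)=L(s,\chi^{-1})$, so the root number is $\pm1$.

Let $T$ be the torus $t\bar t=1$ over $M$. We write $T_v=T(M_v)$ and $T_\infty=\prod_{v|\infty}T_v$, and we denote by $T(\OO_v)$ the maximal compact subgroup of $T_v$. The quotient $[T]=T(M)\backslash T(\A)$ is compact. For a character $\nu$ of $[T]$ set $\tilde\nu(z)=\nu(z/\bar z)$. If $\chi$ has type $0$ and $\nu_\infty(t)=t^{-k}$, then $\chi\tilde\nu$ has type $k$.

\subsection{Theta integrals}\label{theta-sec}

Fix $\delta\in K$ with $\bar\delta=-\delta$ and $\operatorname{Im}\sigma(\delta)>0$ for $\sigma\in\Sigma$. An element $a\in M^\times$ defines a symplectic form
$$\lan x,y\ran=\operatorname{Tr}_{L/\Q}(ax\bar y/\delta)$$
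on $L$. Let $\psi$ be the character of $\A_\Q/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. We equip the Schwartz space $\Sc(\A)=\Sc_\infty\otimes\Sc_f$ with the $L^2$-product $(\ ,\ )$ for the Tamagawa measure, and with the operators
$$\rho(x+\delta y)\varphi(\xi)=\psi(\lan\xi+x/2,\delta y\ran)\varphi(\xi+x),\qquad x,y\in\A.$$
They satisfy $\rho(x)\rho(y)=\psi(\lan x,y\ran/2)\rho(x+y)$ and $\ov{\rho(x)\varphi}=\rho(\bar x)\bar\varphi$ for $x,y\in\A_L$. The functional $\theta(\varphi)=\sum_{\xi\in M}\varphi(\xi)$ is invariant under $\rho(L)$.

A self-dual $\chi$ determines the Weil representation $\omega_\chi$ of $T(\A)$ on $\Sc(\A)$ (see \cite{Ku}, \cite{HKS}). It is unitary, it satisfies $\omega_\chi(t)\rho(x)\omega_\chi(t)^{-1}=\rho(tx)$, and $\theta$ is invariant under $T(M)$. For $t\in T_v$, $t\ne1$, one has
\begin{equation}\label{weil}
\omega_\chi(t)=\gamma_v\,\chi_v\bigl(\delta(t-1)/a\bigr)\,|N_{L/M}(t-1)|_v^{1/2}\int_{L_v}\rho(tx)\rho(-x)\,dx.
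\end{equation}
Here $dx$ is self-dual, and $\gamma_v$ is a Weil index, an eighth root of unity independent of $t$ and $\chi$. This is the formula that the doubling construction gives when $(t,1)$ is written in the big Bruhat cell of $U(1,1)$. Other conventions replace $\chi$ by $\chi^{-1}$, which does not change the $L$-function. From \eqref{weil} we get
$$\omega_{\chi\tilde\nu}=\nu\cdot\omega_\chi,\qquad \ov{\omega_\chi(t)\varphi}=\omega_\chi(t^{-1})\bar\varphi .$$
For the second identity note that two representations whose ratio is constant for $t\neq1$ are equal. Now define
$$I_\chi(\varphi)=\int_{[T]}\theta(\omega_\chi(t)\varphi)\,dt,\qquad
Z_v(\varphi,\varphi')=\int_{T_v}(\omega_\chi(t)\varphi,\varphi')\,dt,$$
and set $B_v(\varphi)=Z_v(\varphi,\bar\varphi)$. Then $I_\chi(\bar\varphi)=\ov{I_\chi(\varphi)}$.

The measures are chosen as follows. Let $S$ be a finite set of finite places such that every finite $v\notin S$ is odd, $\delta$ is a unit at $v$, $\chi_v$ is unramified, and $\OO_{L,v}$ is self-dual. For $v\notin S$ we give $T(\OO_v)$ volume $1$, and we let $\varphi_v^0$ be the positive multiple of $1_{\OO_v}$ of norm $1$. For $v\in S$ we use the measure $|dt/\delta t|_v$, where $\vol(\OO_v)=1$. The group $T_\infty$ is the product of a compact torus and the group $\{g_s: s\in\R^q\}$, where $g_s$ has components $(e^{s_v},e^{-s_v})$ at a complex place $v$. We use the probability measure on the first factor and $ds$ on the second.

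We quote the following facts on the theta correspondence for $U(1)\times U(1)$ from \cite{Ro}, \cite{HKS}, \cite{Y}, \cite{Ya} (see also \cite{B+}). Part (c) is the Rallis inner product formula.

\begin{thm}\label{known}
(a) If $v$ does not split in $L$, then the representation of $T_v$ on $\Sc(M_v)$ is multiplicity free. It contains the trivial character for exactly one class of $a$ modulo local norms. If $v$ is odd and $\chi_v$ is unramified, this is the class for which $L_v$ has a self-dual fractional ideal.

(b) If the root number of $\chi$ is $+1$, then some $a\in M^\times$ lies in these classes at all nonsplit places.

(c) If $\varphi$ and $\varphi'$ are factorizable, with components $\varphi_v^0$ at the finite places outside $S$, then
$$I_\chi(\varphi)\ov{I_\chi(\varphi')}=\frac{\vol[T]}2\cdot\frac{L^S(\half,\chi)}{L^S(1,\kappa)}\prod_{v\in S\text{ or }v|\infty}Z_v(\varphi_v,\varphi_v').$$
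\end{thm}

We will see in section \ref{dol-sec} that at a real place the class in (a) is the positive one. So from now on $a$ is positive at all real places.

\subsection{Taylor expansions of cohomology classes}\label{taylor-sec}

The embeddings $\tau$ identify $V=L\otimes\R$ with $\C^n$. Define $\tau'$ by $\tau'(x)=\ov{\tau(\bar x)}$. Then $\tau'=\tau$ over a real place of $M$, and $\{\tau,\tau'\}$ is the pair of embeddings over a complex place. Set $b_\tau=2i\tau(a/\delta)$ and $z_\tau=\sqrt{b_\tau}\,x_\tau$, with the square roots for $\tau$ and $\tau'$ complex conjugate. Then $\lan\ ,\ \ran$ is the imaginary part of the Hermitian form
$$H(x,y)=\sum_\tau z_\tau(x)\ov{z_{\tau'}(y)},$$
which has signature $(r+q,q)$.

By a {\it lattice} we mean an $\OO_K$-lattice $\Lambda\subset L$ with $\lan\Lambda,\Lambda\ran\subset2\Z$. The torus $A_\Lambda=V/\Lambda$ is isogenous to a power of the CM abelian variety $\C^\Sigma/\OO_K$. Hence it is defined over $\ov\Q$ and has good reduction everywhere. We choose periods $\Omega_\tau\in\C^\times$ such that the forms $\Omega_\tau dx_\tau$ are defined over $\ov\Q$.

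Let $\LL$ be the line bundle on $A_\Lambda$ with Appell--Humbert data $(H,1)$. Its smooth sections are the functions $F$ on $V$ with
$$F(x+\lambda)=e^{\pi i\lan x,\lambda\ran}F(x),\qquad\lambda\in\Lambda,$$
and $F$ is a holomorphic section when $e^{\pi H(x,x)/2}F$ is a holomorphic function. The bundle $\LL$ is the pull-back of the Poincar\'e bundle along the graph of the homomorphism $A_\Lambda\to A_\Lambda^\vee$ given by $H/2$. So it is rigidified at $0$, is compatible with inclusions of lattices, and extends to any model over which this homomorphism is defined. On every fiber of such a model its cohomology lies in degree $q$ and has dimension $[\Lambda^\vee:\Lambda]^{1/2}$ (\cite{Mu}, \S16).

Fix $\alpha\in\OO_K$ with $\Q(\alpha)=K$ such that $N=\alpha\bar\alpha$ is an integer greater than $1$. Then $\alpha^*\LL=\LL^N$.

\begin{lem}\label{triv-lem}
Over a field of characteristic $0$ over which $(A_\Lambda,\LL,\alpha)$ is defined, the completion $\hat\LL$ of $\LL$ at $0$ has a unique generator $e$ with $e(0)=1$ and $\alpha^*e=e^N$. Over $\C$ it is $e^{-\pi H(x,x)/2}$.
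\end{lem}

\begin{proof}
The logarithm of the ratio of two such generators is a series $\sum c_jz^j$ with $c_j(\alpha^j-N)=0$. Comparing absolute values, we see that $\alpha^j=N$ forces $|j|=2$. This would give $\sigma_1(\alpha)=\ov{\sigma_2(\alpha)}$ for some $\sigma_1,\sigma_2\in\Sigma$, which is impossible. So $e$ is unique. The given complex generator has the required properties, and by uniqueness it descends to any field of definition.
\end{proof}

We use $e$ to view elements of $\hat\LL$ as power series. Let $\Gamma\subset T(M)\cap\OO_L^\times$ be a torsion-free subgroup of finite index on which $N_{L/K}=1$. Its image $\log\Gamma$ in $\R^q$ is a lattice isomorphic to $\Gamma$, and we fix an orientation of $\R^q$. If $\Lambda$ is an $\OO_L$-module, then $\Gamma$ acts on $(A_\Lambda,\LL)$.

\begin{defi}
The {\it Taylor expansion} is the composite map
$$\Theta:H^q(A_\Lambda,\LL)^\Gamma\simeq H^q(\Gamma,R\Gamma(A_\Lambda,\LL))\to H^q(\Gamma,\hat\LL)\simeq\hat\LL_\Gamma .$$
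The first isomorphism holds because $\LL$ has no cohomology below degree $q$. The last one is Poincar\'e duality for $\Gamma\simeq\Z^q$, and $\hat\LL_\Gamma$ denotes the coinvariants. We set
$$\Theta_k(u)=(\partial^k\Theta(u))(0),\qquad\partial_\tau=\partial/\partial z_\tau .$$
\end{defi}

The number $\Theta_k(u)$ is well defined, because $\gamma^k=1$ for $\gamma\in\Gamma$. The map $\Theta$ makes sense for integral models, and it commutes with flat extension of scalars and with passage to a sublattice. In particular,
\begin{equation}\label{alg}
\Omega^{-k}\Theta_k(u)\in\ov\Q\quad\text{if $u$ is defined over }\ov\Q .
\end{equation}

\subsection{Statement of the results}

Let $p$ be an odd prime. Let $\Sigma_p$ be the set of primes of $L$ induced by the embeddings $\tau:L\to\ov\Q\subset\C_p$. The type $\Sigma$ is {\it ordinary} if $\Sigma_p$ and $\ov{\Sigma_p}$ are disjoint.

Let $G$ be the quotient of $T(\A_f)$ by the closure of $T(M)\prod_{v\nmid p}T(\OO_v)$. We call a character $\nu$ of $[T]$ {\it admissible of type $k$} if it is trivial on $T(\OO_v)$ for all finite $v\nmid p$ and $\nu_\infty(t)=t^{-k}$. Its $p$-adic avatar $\hat\nu(t)=\nu(t)t_p^{-k}$ is a character of $G$. Admissible characters of every type exist. So every self-dual character has the form $\chi\tilde\nu$ with $\chi$ of type $0$ and $\nu$ admissible.

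\begin{thm}\label{main1}
Let $\Sigma$ be ordinary, and let $\chi$ be self-dual of type $0$ with root number $+1$. There is an $\OO_{\C_p}$-valued measure $\vartheta$ on $G$ with the following property. For every admissible $\nu$, of any type $k$, the number $\Omega_p^{-k}\int\hat\nu\,d\vartheta$ is algebraic, and
$$\Bigl(\frac1{\Omega_p^{k}}\int_G\hat\nu\,d\vartheta\Bigr)^2
=C\,\nu(t_0)\prod_{\PP\in\Sigma_p}\gamma\bigl(\half,(\chi\tilde\nu)_\PP,\psi_\PP\bigr)\cdot
\frac{k!\,\pi^{|k|}}{\Omega^{2k+1}}\,L^{(p)}(\half,\chi\tilde\nu).$$
The constant $C\in\C^\times$, the element $t_0\in T(\A_f^p)$, the additive characters $\psi_\PP$ and the $p$-adic periods $\Omega_{p,\tau}\in\C_p^\times$ do not depend on $\nu$.
\end{thm}

The periods $\Omega_{p,\tau}$ are defined in \eqref{p-period}. The constant $C$ is algebraic as soon as $\vartheta\ne0$, since $L(\half,\chi')/\prod_\tau\Omega_\tau$ is algebraic for every $\chi'$ of type $0$ by \cite{KS1}. In particular, all zeros of a nonzero anticyclotomic $p$-adic $L$-function of this kind have even multiplicity.

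We do not determine $C$ for general $K$. The second theorem has no undetermined constant, and it also applies to inert primes. Let $K$ be imaginary quadratic, and let $p$ be an odd prime unramified in $K$. Let $\kk\subset\ov\Q$ be the maximal extension of $\Q$ unramified at $p$, and let $R$ be the integral closure of $\Z_{(p)}$ in $\kk$. The curve $\C/\OO_K$ has a smooth model $E$ over $R$, as one sees by adding a level $4$ structure. Choose $\Omega_0$ so that $\Omega_0dx$ generates the differentials of $E$. Here a type is a single integer, which we denote by $j$.

\begin{thm}\label{main2}
In this situation let $\chi$ be self-dual of type $j\ge0$ and unramified above $p$. Suppose that its components at the finite places prime to $p$ take values in $\kk$. Then
$$|d_M|^{j+1/2}\Bigl(\frac{j!\,\pi^j}{\Omega_0^{2j+1}}\Bigr)^nL(\half,\chi)$$
is a $p$-unit times the square of an element of $\kk$. Hence it is either zero or has even valuation at every place above $p$, the valuation of $p$ being $1$.
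\end{thm}

Here $M$ is any number field not containing $K$, and $p$ may ramify in $M$. For example, the theorem applies to all odd powers of the Hecke character of a CM elliptic curve over $M$ with good reduction above $p$.

\section{Calculations}

We first identify the theta integrals with the numbers $\Theta_k(u)$. Both theorems then follow from a study of integral models of $(A_\Lambda,\LL)$.

\subsection{Split places}

Suppose that $L_v=L_w\times L_{\bar w}$, and identify both factors with $M_v$, so that $\chi_{\bar w}=\chi_w^{-1}$. The {\it split model} of the local representation is the space $\Sc(L_w)$ with
$$\rho(x)f(\xi)=f(\xi+x),\qquad\rho(y)f(\xi)=\psi(\lan\xi,y\ran)f(\xi)\qquad(x\in L_w,\ y\in L_{\bar w}).$$
Let $v$ be finite, of residue characteristic $\ell$. Then the unitary isomorphism with the original model is an integral operator whose kernel is a power of $\sqrt\ell$ times a function with values in the $\ell$-power roots of unity.

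\begin{lem}\label{split-lem}
In the split model
\begin{equation}\label{split}
\omega_\chi(t)f(\xi)=\chi_w(t_w)|t_w|_v^{-1/2}f(\xi/t_w).
\end{equation}
If $v$ is finite, then
$$B_v(f)=\varepsilon_v\,\gamma(\half,\chi_{\bar w},\psi_{\bar w})\,\zeta(f)^2,\qquad
\zeta(f)=\int f(\xi)\chi_{\bar w}(\xi)|\xi|_v^{-1/2}d\xi.$$
Here the additive character $\psi_{\bar w}$ and the constant $\varepsilon_v$ do not depend on $\chi$ and $f$, and $\varepsilon_v$ is an eighth root of unity times a power of $\sqrt\ell$.
\end{lem}

\begin{proof}
Write $x=(x_1,x_2)$ in \eqref{weil} and apply the operator to $f$. The phase of the integrand at $\xi$ is $\psi(\lan\xi+t_wx_1,(t_w^{-1}-1)x_2\ran)$. So integration over $x_2$ forces $x_1=-\xi/t_w$, and the normalized integral equals $|t_w|_v^{-1/2}f(\xi/t_w)$. Since $\chi_v(t-1)=\chi_w(-t_w)$, we get \eqref{split} up to a constant, which must be $1$.

Substituting $t_w=\xi/y$, we find that $Z_v(f,f')$ is $\zeta(f)\ov{\zeta(f')}$ times a ratio of Haar measures. Complex conjugation in the original model interchanges the two kinds of operators $\rho$. Hence in the split model it sends $f$ to the complex conjugate of the Fourier transform $\hat f$, times a Weil index. The formula for $B_v$ is now Tate's local functional equation.
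\end{proof}

\subsection{Connection with Dolbeault cohomology}\label{dol-sec}

Let $\Sc^\Lambda\subset\Sc_f$ be the subspace fixed by the operators $\rho(\lambda_f)$, $\lambda\in\Lambda$. For $\varphi\in\Sc_\infty\otimes\Sc^\Lambda$ the function
$$F_\varphi(x)=\theta(\rho(x)\varphi),\qquad x\in V,$$
is a smooth section of $\LL$. By the Plancherel formula its $L^2$-norm for the probability measure on $A_\Lambda$ equals $\|\varphi\|$. For $\lambda\in\Lambda^\vee$ we have
\begin{equation}\label{transl}
F_{\rho(-\lambda_f)\varphi}(x)=e^{-\pi i\lan x,\lambda\ran}F_\varphi(x+\lambda).
\end{equation}
The right side is the action of an element of finite order of the theta group of $\LL$.

Define operators on $\Sc_\infty$ by $d\rho(y)=\sum_\tau(z_\tau(y)D_\tau+\ov{z_\tau(y)}\,\bar D_\tau)$. On $F_\varphi$ they act as
$$D_\tau=\partial_\tau-\tfrac\pi2\bar z_{\tau'},\qquad\bar D_\tau=\bar\partial_\tau+\tfrac\pi2z_{\tau'}.$$
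Consider the complex $\mathcal C=\Sc_\infty\otimes\bigwedge(d\bar z_\tau)$ with differential $\bar D=\sum\bar D_\tau d\bar z_\tau$. Each $\varphi_f\in\Sc^\Lambda$ gives a morphism $F(\,\cdot\otimes\varphi_f)$ from $\mathcal C$ to the Dolbeault complex of $\LL$.

Let $\omega^0$ be the representation of $T_\infty$ given by \eqref{weil} for type $0$. For type $k$ the representation is $t^{-k}\omega^0(t)$. We let $t\in T_\infty$ act on $\mathcal C$ by $\omega^0(t)\otimes(t^{-1})^*$. This action commutes with $\bar D$. Everything here is a tensor product over the archimedean places of $M$.

\medskip\noindent{\it A real place.}
We have $[D_\tau,\bar D_\tau]=\pi$. Let $\phi_v$ be a real unit vector with $\bar D_\tau\phi_v=0$. Then $(\rho(x)\phi_v,\phi_v)=e^{-\pi|z|^2/2}$. So the normalized integral in \eqref{weil} acts on $\phi_v$ by
$$|t-1|\int_\C e^{-\pi(1-\bar t)|z|^2}dz=\frac{1-t}{|1-t|}.$$
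Up to a constant this cancels $\chi_v(t-1)$ for type $0$. Hence $\phi_v$ is fixed by $\omega^0$. For type $k$ the vector $\varphi_v^k=D_\tau^{k_\tau}\phi_v$ is therefore fixed by $\omega_\chi$. This proves the claim made after Theorem \ref{known}. The vector $\varphi_v^k$ is real, and
\begin{equation}\label{B-real}
B_v(\varphi_v^k)=k_\tau!\,\pi^{k_\tau}.
\end{equation}

\medskip\noindent{\it A complex place.}
Set $z_\pm=(z_\tau\pm z_{\tau'})/\sqrt2$, so that $H=|z_+|^2-|z_-|^2$. Let $D_\pm$, $\bar D_\pm$ be the corresponding operators. In the split model with coordinate $\xi=z_\tau$ they are
$$D_\pm=(\partial_\xi\mp\pi\bar\xi)/\sqrt2,\qquad\bar D_\pm=(\partial_{\bar\xi}\pm\pi\xi)/\sqrt2 .$$
Let $\phi_v$ be a unit vector killed by $\bar D_+$ and $D_-$. It is a multiple of $e^{-\pi|\xi|^2}$. Complex conjugation in the original model interchanges $D_\tau$ and $D_{\tau'}$, so we can choose $\phi_v$ to be real there. Set
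$$\alpha_v=\phi_v\,d\bar z_-,\qquad\beta_v=\pi^{-1}D_+\phi_v .$$

\begin{lem}\label{exact-lem}
The elements $\alpha_v$ and $\beta_v$ are fixed by the compact part of $T_v$. One has $\bar D\alpha_v=0$ and
$$\frac d{ds}\,g_s\alpha_v=\bar D(g_s\beta_v).$$
\end{lem}

\begin{proof}
By \eqref{split}, an element $t$ with $|t|=1$ multiplies $\phi_v$ by $\bar t$ and fixes $\bar\xi\phi_v$. It multiplies $d\bar z_-$ by $t$. This gives the first assertion, and the second follows from $\bar D_+\phi_v=0$. It suffices to check the last one at $s=0$. There the derivative of $g_s\phi_v$ is
$$(2\pi|\xi|^2-1)\phi_v=\pi^{-1}\bar D_-D_+\phi_v,$$
and the derivative of $g_sd\bar z_-$ is $-d\bar z_+$. It remains to use $\bar D_+D_+\phi_v=-\pi\phi_v$.
\end{proof}

Write $m=k_\tau=k_{\tau'}$ and set
$$\varphi_v^k=(D_\tau D_{\tau'})^m\beta_v=2^{-m}\pi^{-1}D_+^{2m+1}\phi_v .$$
This vector is real and has squared norm $4^{-m}(2m+1)!\,\pi^{2m-1}$. For type $k$ it is fixed by the compact part of $T_v$. In the split model it is a multiple of $\bar\xi^{2m+1}e^{-\pi|\xi|^2}$, so its normalized matrix coefficient at $g_s$ is $(\cosh s)^{-2m-2}$. The integral of this function over $\R$ is $2\cdot4^m(m!)^2/(2m+1)!$. Hence
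\begin{equation}\label{B-complex}
B_v(\varphi_v^k)=2(m!)^2\pi^{2m-1}.
\end{equation}

\medskip
Now let $\alpha_\infty\in\mathcal C^q$ be the product of the $\phi_v$ over the real places and the $\alpha_v$ over the complex places. We define
$$u:\Sc^\Lambda\to H^q(A_\Lambda,\LL),\qquad u(\varphi_f)=[F(\alpha_\infty\otimes\varphi_f)].$$
The form $F(\alpha_\infty\otimes\varphi_f)$ is harmonic for the flat metric in which the coordinates $z_\tau$ (at the real places) and $z_\pm$ are orthonormal. So $u$ is injective, and by comparing dimensions it is an isomorphism.

By \eqref{transl}, $u$ is compatible with the irreducible action of a finite Heisenberg group. On both sides this action is defined over $\ov\Q$. By Schur's lemma there is a constant $c\in\C^\times$ such that
\begin{equation}\label{c-eq}
c\,u(\varphi_f)\text{ is defined over $\ov\Q$ whenever $\varphi_f$ has algebraic values.}
\end{equation}

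\subsection{The square root formula}

Set $\varphi_\infty^k=\bigotimes_{v|\infty}\varphi_v^k$. Let $U\subset T(\A_f)$ be a compact open subgroup, so small that $\Gamma=T(M)\cap U$ satisfies the conditions of section \ref{taylor-sec}. Let $t_1,\dots,t_h$ represent $T(M)\backslash T(\A_f)/U$. By weak approximation we may take $t_i\in T(\A_f^p)$.

\begin{prop}\label{main-prop}
Let $\chi$ be self-dual of type $k$, and let $\varphi_f$ be fixed by $\omega_\chi(U)$. Then the classes $u(\omega_\chi(t_i)\varphi_f)$ are $\Gamma$-invariant, and for a suitable orientation of $\R^q$
\begin{equation}\label{I-Theta}
I_\chi(\varphi_\infty^k\otimes\varphi_f)=\vol(U)\sum_i\Theta_k\bigl(u(\omega_\chi(t_i)\varphi_f)\bigr).
\end{equation}
If moreover $\varphi_f=\bigotimes\varphi_v$ with $\varphi_v=\varphi_v^0$ outside $S$, then
\begin{equation}\label{square}
I_\chi(\varphi_\infty^k\otimes\varphi_f)^2=\frac{|d_M\,N_{L/\Q}\delta|^{1/2}}{2^{r+q}}\,k!\,\pi^{|k|-n}\,L^S(\half,\chi)\prod_{v\in S}B_v(\varphi_v).
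\end{equation}
\end{prop}

\begin{proof}
Choose an $\OO_L$-stable lattice $\Lambda$ that fixes all the vectors involved. Since $\theta$ is $T(M)$-invariant and $\gamma^k=1$, we have
\begin{equation}\label{equiv}
\gamma^*F(x\otimes\varphi_f)=F(\gamma^{-1}x\otimes\varphi_f)\qquad(\gamma\in\Gamma,\ x\in\mathcal C).
\end{equation}
Let $\Gamma$ act on $\R^q$ by translations through $\log\Gamma$. The cohomology $H^*(\Gamma,R\Gamma(A_\Lambda,\LL))$ is computed by the complex of $\Gamma$-invariant smooth $\LL$-valued forms on $\R^q\times A_\Lambda$ that involve only the $ds_v$ and the $d\bar z_\tau$. Its differential is $d_s+\bar\partial$. Consider
$$\Psi=\bigotimes_{v\text{ real}}\phi_v\otimes\bigotimes_{v\text{ complex}}\bigl(g_{s_v}\alpha_v+ds_v\cdot g_{s_v}\beta_v\bigr).$$
By Lemma \ref{exact-lem} and \eqref{equiv}, the form $F(\Psi\otimes\varphi_f)$ is closed and $\Gamma$-invariant. On the fiber $s=0$ it represents $u(\varphi_f)$. So this class is invariant, and $F(\Psi\otimes\varphi_f)$ represents its equivariant lift.

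The functional defining $\Theta_k$ extends to smooth sections as
$$F\mapsto\partial^k(e^{\pi H(x,x)/2}F)(0)=(D^kF)(0).$$
Extend it by zero to the forms that involve some $d\bar z_\tau$. We obtain a $\Gamma$-equivariant morphism to the de Rham complex of $\R^q$. Since $D^k$ commutes with $g_s$, it follows that
$$\Theta_k(u(\varphi_f))=\int_{\R^q/\log\Gamma}\theta\bigl(\omega^0(g_s)\varphi_\infty^k\otimes\varphi_f\bigr)\,ds .$$
We have $\omega^0(g_s)=\omega_\chi(g_s)$, and the compact part of $T_\infty$ fixes $\varphi_\infty^k$ under $\omega_\chi$. So the right side is the integral of $\theta(\omega_\chi(t)\varphi_\infty^k\otimes\varphi_f)$ over $\Gamma\backslash T_\infty$. Applying this to each $\omega_\chi(t_i)\varphi_f$ and summing gives \eqref{I-Theta}.

For \eqref{square} we apply Theorem \ref{known}(c) with $\varphi'=\bar\varphi$. The Tamagawa number of $T$ is $2$. The measure $|dt/\delta t|_v$ is $2\pi/|\tau\delta|$ times our measure at a real place, and $4\pi/|\tau\delta|^2$ times our measure at a complex place. Hence
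$$\vol[T]=2\,|d_M\,N_{L/\Q}\delta|^{1/2}(2\pi)^{-r}(4\pi)^{-q}L^S(1,\kappa).$$
It remains to substitute \eqref{B-real} and \eqref{B-complex}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Choose $a$ as in Theorem \ref{known}(b), and let $S$ contain the places above $p$. We begin by choosing vectors $\varphi_v$ for $v\in S$, $v\nmid p$. They will have algebraic values and be fixed by $T(\OO_v)$.

If $v$ is nonsplit, let $\varphi_v$ span the line of $T_v$-invariants. This line is stable under complex conjugation, so $B_v(\varphi_v)\ne0$. An admissible $\nu$ is trivial on $T_v$. So neither $B_v(\varphi_v)$ nor the Euler factor at $v$ changes when $\chi$ is replaced by $\chi\tilde\nu$.

If $v$ is split, we take $\varphi_v=1_{\OO_v}$ in the split model when $\chi_w$ is unramified, and $\varphi_v=\chi_w1_{\OO_v^\times}$ otherwise. For the character $\chi\tilde\nu$ the integral $\zeta(\varphi_v)$ is then a constant times $L(\half,(\chi\tilde\nu)_{\bar w})$. By Lemma \ref{split-lem},
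$$B_v(\varphi_v)=\text{const}\cdot\epsilon(\half,(\chi\tilde\nu)_{\bar w},\psi_{\bar w})\,L_v(\half,\chi\tilde\nu).$$
Since $\nu_v$ is unramified, the $\epsilon$-factor is a constant times the value of $\nu_v$ at a fixed element of $T_v$. Altogether,
\begin{equation}\label{away}
L^S(\half,\chi\tilde\nu)\prod_{v\in S,\ v\nmid p}B_v(\varphi_v)=C'\,\nu(t_0)\,L^{(p)}(\half,\chi\tilde\nu),
\end{equation}
with $C'\ne0$ and $t_0\in T(\A_f^p)$ independent of $\nu$. Let $\varphi^p$ be the product of these vectors and of the $\varphi_v^0$, $v\notin S$.

Write $L\otimes\Q_p=L^+\times L^-$, where $L^+$ is the product of the completions at the primes in $\Sigma_p$. Both factors are identified with $M_p=M\otimes\Q_p$. At $p$ we use the split model $\Sc(L^-)$, and we identify $T(M_p)$ with $M_p^\times$ by the projection to $L^-$. Let $X=\OO_M\otimes\Z_p\subset L^-$, and let $Y\subset L^+$ be the dual lattice.

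Take $U=U^pU_p$ as above, with $U_p\subset X^\times$ a principal congruence subgroup on which the components of $\chi$ are trivial. Put $\varphi_i=\omega_\chi(t_i)\varphi^p$. Choose an $\OO_L$-stable lattice $\Lambda$ with $\Lambda_p=Y\oplus X$ that fixes all the vectors $\varphi_i\otimes1_X$. The classes
$$u_i=c\,u(\varphi_i\otimes1_X)$$
are $\Gamma$-invariant, and they are algebraic by \eqref{c-eq}. Let $A$ be the smooth model of $A_\Lambda$ over $\OO=\OO_{\C_p}$. After multiplying $c$ by a power of $p$ we have $u_i\in H^q(A,\LL)$.

\medskip\noindent{\it The formal group.}
Since $\Sigma$ is ordinary, the formal group $\hat A$ is a formal torus, with torsion points $L^+/Y$. An element $\xi\in X$ gives the character $y\mapsto\psi(\lan y,\xi\ran)$ of these points, and this identifies $X$ with the character module of $\hat A$. So functions on $\hat A$ are $\OO$-valued measures on $X$. Translation by $y$ multiplies a measure by $\psi(\lan y,\xi\ran)$.

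An invariant derivation multiplies a measure by a linear function of $\xi$. For $\partial_\tau$ this function is nonzero and $\OO_M$-linear through $\tau$. We define $\Omega_{p,\tau}$ by the rule
\begin{equation}\label{p-period}
\Omega_\tau^{-1}\partial_\tau\ \text{ acts as multiplication by }\ \tau(\xi)/\Omega_{p,\tau}.
\end{equation}

Next we trivialize $\LL$ on $\hat A$. For $m\ge1$ let $A'_m$ and $A''_m$ be the models obtained by replacing $\Lambda_p$ with $Y\oplus p^mX$ and $p^{-m}Y\oplus p^mX$, respectively. The isogeny $A'_m\to A$ is \'etale, so it identifies the formal groups. The isogeny $A'_m\to A''_m$ has kernel $\hat A[p^m]$.

The bundle $\LL$ on $A'_m$ is pulled back from $A''_m$. Hence $\hat A[p^m]$ acts on it, and the rigidification on $A''_m$ gives an invariant generator of $\LL|_{\hat A[p^m]}$. These generators are compatible as $m$ varies, because $A'_{m+1}/\hat A[p^m]$ maps to both $A''_m$ and $A''_{m+1}$. In the limit we get a generator of $\hat\LL$ over $\OO$ that is invariant under all the groups $\hat A[p^m]$.

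The construction commutes with $\Gamma$, with $\alpha$ and with tensor powers. So this generator is the generator $e$ of Lemma \ref{triv-lem}. Therefore $\Theta(u_i)$ is an $\OO$-valued measure on $X$, taken modulo the action of $\Gamma$. We can integrate $\Gamma$-invariant continuous functions against it.

Let $f$ be a $\Gamma$-invariant function on $X/p^mX$ with algebraic values. We claim that
\begin{equation}\label{moments}
\int_Xf(\xi)\,\xi^k\,d\Theta(u_i)=\Omega_p^k\cdot\Omega^{-k}\Theta_k\bigl(c\,u(\varphi_i\otimes f)\bigr).
\end{equation}
Write $f(\xi)=\sum_yf_y\psi(\lan y,\xi\ran)$ with $y\in p^{-m}Y/Y$. Let $\mathbf f$ be the corresponding combination of the translations by $y$, acting on $\LL$ over $A'_m$. After multiplying $f$ by a constant we may assume that all $f_y$ lie in $\OO$. The operator $\mathbf f$ commutes with $\Gamma$ and with restriction to $\hat A$, so it commutes with $\Theta$. By \eqref{transl} we have $\mathbf fu_i=c\,u(\varphi_i\otimes f)$. Since $e$ is invariant under the translations, $\mathbf f$ acts on measures as multiplication by $f$. Now \eqref{moments} follows from \eqref{p-period}. The factor after $\Omega_p^k$ is algebraic by \eqref{alg}.

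\medskip\noindent{\it The measure.}
For a continuous function $g$ on $G$ we set
$$\int_Gg\,d\vartheta=\sum_i\int_X1_{U_p}(\xi)\,g(t_i\xi)\,d\Theta(u_i).$$
The integrands are $\Gamma$-invariant, because $g$ is invariant under $T(M)$ and $U^p$. So $\vartheta$ is an $\OO$-valued measure.

Let $\nu$ be admissible of type $k$, and put $f_\nu=\nu_p1_{U_p}$. The components of an element of $T(M_p)$ in $L^+$ and $L^-$ are inverse to each other. Hence
$$\hat\nu(t_i\xi)=\nu(t_i)\nu_p(\xi)\,\xi^k\qquad(\xi\in U_p).$$
By \eqref{split} the vector $\varphi^p\otimes f_\nu$ is fixed by $\omega_{\chi\tilde\nu}(U)$. So \eqref{moments} and \eqref{I-Theta} give
$$\frac1{\Omega_p^k}\int_G\hat\nu\,d\vartheta=\frac c{\vol(U)\,\Omega^k}\,I_{\chi\tilde\nu}(\varphi_\infty^k\otimes\varphi^p\otimes f_\nu),$$
and this number is algebraic.

We square it and apply \eqref{square} and \eqref{away}. For the character $\chi\tilde\nu$ the product of the integrals $\zeta(f_{\nu,v})$ over $v|p$ is the volume of $U_p$. By Lemma \ref{split-lem} the product of the factors $B_v(f_{\nu,v})$ over $v|p$ is therefore a nonzero constant times $\prod_{\PP\in\Sigma_p}\gamma(\half,(\chi\tilde\nu)_\PP,\psi_\PP)$. This is the required formula. \qed

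\subsection{Proof of Theorem \ref{main2}}

We may assume that $L(\half,\chi)\neq0$, so that the root number is $+1$. Take $\delta=\sqrt{d_K}$, and choose $a$ as in Theorem \ref{known}(b). By part (a) and weak approximation we can multiply $a$ by a norm so that $\OO_L\otimes\Z_p$ becomes self-dual. Then we can choose $S$ prime to $p$, and
\begin{equation}\label{b-eq}
\prod_\tau b_\tau\sim N_{M/\Q}(a)\sim d_M^{-1}.
\end{equation}

We use only lattices with $\Lambda_p=\OO_L\otimes\Z_p$. For these, $A_\Lambda$ has the smooth model $\Lambda\otimes_{\OO_K}E$ over $R$. Let $H_\Lambda$ be the $R$-module $H^q$ of $\LL$ on this model. Let $\Sc_R\subset\Sc_f$ consist of the products of $\bigotimes_{v|p}\varphi_v^0$ with $R$-valued functions on $\A_f^p$, and put $\Sc_R^\Lambda=\Sc_R\cap\Sc^\Lambda$.

The index $[\Lambda^\vee:\Lambda]$ is prime to $p$. Hence the Hermitian product is perfect on $\Sc_R^\Lambda$, and the operators $\rho(\lambda_f)$, $\lambda\in\Lambda^\vee/\Lambda$, form an $R$-basis of $\operatorname{End}_R\Sc_R^\Lambda$. The values of $\chi$ at finite places prime to $p$ are $p$-units, so they lie in $R^\times$. By \eqref{weil} the group $T(\A_f^p)$ preserves $\Sc_R$.

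\begin{lem}\label{norm-lem}
One has $H_\Lambda=c\,u(\Sc_R^\Lambda)$ with $c^2\sim(\pi/\Omega_0)^n$.
\end{lem}

\begin{proof}
The operators \eqref{transl} cover translations by $R$-points and have finite order prime to $p$. So they are defined over $R$ and preserve $H_\Lambda$. They span a full matrix algebra, and finitely generated ideals of $R$ are principal. Hence $H_\Lambda=c\,u(\Sc_R^\Lambda)$ for some $c\in\C^\times$. Modulo $R^\times$ the constant $c$ does not depend on $\Lambda$, because enlarging $\Lambda$ amounts on both sides to taking invariants of a group of order prime to $p$.

Take $\Lambda$ stable under $x\mapsto\bar x$. This map is an isomorphism of $(A_\Lambda,\LL)$ with its complex conjugate. Both have good reduction over $R$, so the isomorphism is defined over $\kk$ and extends over $R$. Thus the antilinear operator $F\mapsto\ov{F(\bar x)}$ preserves $H_\Lambda$. It sends $u(\varphi_f)$ to $(-1)^qu(\bar\varphi_f)$. Hence $\bar c\sim c$. In the same way $\ov{\Omega_0}\sim\Omega_0$. So it suffices to compute $|c|$.

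The element $\alpha_\infty$, and with it the map $u$, can be formed from any basis of $V$ in which $H$ is diagonal with entries $\pm1$. A change of basis in $U(r+q)\times U(q)$ multiplies $\alpha_\infty$ by a number of modulus $1$. A hyperbolic rotation in a coordinate plane changes $\alpha_\infty$ by an exact element, by the computation in Lemma \ref{exact-lem}. These transformations generate $U(r+q,q)$. So $|c|$ can be computed in any such basis.

Since $p$ is odd and unramified in $K$, the unimodular Hermitian module $\OO_L\otimes\Z_{(p)}$ has an orthogonal basis over $\OO_K\otimes\Z_{(p)}$. We take for $\Lambda$ the span of suitable multiples of its vectors. Then $(A_\Lambda,\LL)$ is a product of $n$ pairs $(E,\LL_i)$, where the degree of $\LL_i$ is even and prime to $p$. By the K\"unneth formula $|c|\sim\prod|c_i|$, where the integral cohomology of $\LL_i$ is $c_i$ times the span of an orthonormal basis of harmonic forms. We must show that $|c_i|^2\sim\pi/|\Omega_0|$.

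Write $\OO_K=\Z+\Z\tau_0$ and $y=\operatorname{Im}\tau_0$, so that $y\sim1$. Suppose first that the degree $m$ is positive. The classical theta functions of level $m$ give an orthonormal basis $(F_l)$, $l\in\Z/m\Z$, whose $R$-span is stable under the theta group, and
$$F_l(0)=(2my)^{1/4}\sum_{b\equiv l\bmod m}e^{\pi i\tau_0b^2/m}.$$
The bundle is globally generated over $R$. So the numbers $c_iF_l(0)$ generate the unit ideal.

Divide the last sum by Dedekind's function $\eta(\tau_0)$. We get the value at $\tau_0$ of a modular function without poles in the upper half-plane, whose expansions at all cusps are integral over $\Z[1/m]$. Such a value is integral at $p$. For $l=0$ it equals
$$\frac{\eta(m\tau_0)^5}{\eta(m\tau_0/2)^2\,\eta(2m\tau_0)^2\,\eta(\tau_0)},$$
which is a $p$-unit. So $c_i\sim\eta(\tau_0)^{-1}$. The discriminant $(2\pi/\Omega_0)^{12}\eta(\tau_0)^{24}$ of $E$ is a unit, and therefore $|c_i|^2\sim\pi/|\Omega_0|$.

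In degree $-m$ the forms $\ov{F_l}\,(m/y)^{1/2}d\bar x$ are an orthonormal basis. The Serre pairing $(2\pi i)^{-1}\int F\beta\wedge\Omega_0dx$ of a section $F$ and a form $\beta$ is perfect over $R$. On our bases it is diagonal, with entries $\pm(my)^{1/2}\Omega_0/\pi$. Hence $|c_i|^2\sim\pi/|\Omega_0|$ in this case too.
\end{proof}

\begin{lem}\label{local-lem}
For every $v\in S$ there is an $R$-valued function $\varphi_v$ such that $B_v(\varphi_v)/L_v(\half,\chi)$ is a $p$-unit times the square of an element of $\kk^\times$.
\end{lem}

\begin{proof}
Let $v$ be split. Take $\varphi_v=\chi_w1_{\OO_v^\times}$ in the split model. The $\epsilon$-factor of $\chi_{\bar w}$ is a $p$-unit. So by Lemma \ref{split-lem} the quotient is a $p$-unit times $(\zeta(\varphi_v)/L(\half,\chi_{\bar w}))^2$.

Let $v$ be nonsplit, with residue field of order $q_v$. Write $T_v=P\times T'$, where $P$ is a finite $p$-group and $T'$ has pro-order prime to $p$. Then $\vol(T')\sim1$. The group $P$ is trivial unless $L_v/M_v$ is unramified, in which case $|P|\sim q_v+1$. If $\chi_v$ is ramified then $L_v(\half,\chi)=1$. Otherwise
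$$L_v(\half,\chi)=(1+q_v^{-1})^{-1}\sim|P|^{-1}.$$

Choose a small fractional ideal $\Lambda_v\subset L_v$ that fixes the line of $T_v$-invariants. Let $W$ be the module of $R$-valued functions fixed by $\rho(\Lambda_v)$. Let $\varphi_1$ generate $W^{T_v}$, so that $\bar\varphi_1\in R^\times\varphi_1$. Averaging over $T'$ is an orthogonal projector $e'$ of $W$. So the Hermitian product is perfect on $W'=e'W$.

If $W'$ has rank $1$, then $B_v(\varphi_1)\sim|P|$. This finishes the proof when $P$ is trivial.

Now let $P\ne1$. Then $L_v/M_v$ is unramified, and $\chi'(z/\bar z)=\chi_v(z)$, $z\in\OO_{L,v}^\times$, defines a character $\chi'$ of $T_v$. It is trivial on $P$, because $\kk$ contains no nontrivial $p$-th root of unity. Suppose that $t-1$ is a unit. Then the integral in \eqref{weil} acts on $W$ as
$$\vol(\Lambda_v)\sum_{x\in\Lambda_v^\vee/\Lambda_v}\rho(tx)\rho(-x).$$
Only $x=0$ contributes to the trace, so this operator has trace $1$. Writing $t-1=(z-\bar z)/\bar z$, we find that $\omega_\chi(t)$ has trace $\varepsilon\chi'(t)$ on $W$, with a constant $\varepsilon$ of modulus $1$. This applies to all $t\notin T'$. Hence every $s\in P$, $s\ne1$, has trace $\varepsilon$ on $W'$ if $\chi_v$ is unramified, and trace $0$ if $\chi_v$ is ramified.

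Let $\chi_v$ be unramified. The character of $P$ on $W'$ is then $m$ times the regular character plus $\varepsilon$ times the trivial one. By Theorem \ref{known}(a) we have $m\in\{0,1\}$ and $m+\varepsilon=1$. So $m=0$, the module $W'$ has rank $1$, and we can take $\varphi_v=\varphi_1$.

Let $\chi_v$ be ramified. Then $|P|$ divides the rank of $W'$. Expand $e'$ in the basis $\rho(x)$, $x\in\Lambda_v^\vee/\Lambda_v$. The coefficient of $\rho(0)$ is $\operatorname{rk}W'/\operatorname{rk}W\in|P|R$. The group $P$ permutes the other basis elements freely, up to sign. Since $e'$ commutes with $P$, it follows that
$$e'=\sum_{s\in P}\omega_\chi(s)\,Q\,\omega_\chi(s)^{-1}\quad\text{for some }Q\in\operatorname{End}_RW.$$
Define $l:W\to R$ by $\int_{T_v}\omega_\chi(t)\varphi\,dt=l(\varphi)\varphi_1$, and put $\varphi_v=Q\varphi_1$. The last identity shows that $l(\varphi_v)=\vol(T')$ is a unit, and then so is $l(\bar\varphi_v)$.

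The form $Z_v(\varphi,\varphi')=l(\varphi)(\varphi_1,\varphi')$ is Hermitian, so it equals $z\,l(\varphi)\ov{l(\varphi')}$ for some $z\in R$. The function $(\varphi_1,\cdot)$ takes a unit value on $W$, because $\varphi_1$ is primitive. Hence $z$ is a unit, and $B_v(\varphi_v)\sim1$.
\end{proof}

We can now finish the proof. Let $\varphi_f\in\Sc_R$ be the product of the vectors of Lemma \ref{local-lem} and of the $\varphi_v^0$, $v\notin S$. Let $I=I_\chi(\varphi_\infty^j\otimes\varphi_f)$. By Lemma \ref{norm-lem} the classes $c\,u(\omega_\chi(t_i)\varphi_f)$ are defined over $\kk$.

In coordinates given by a $K$-basis of $L$, the operator $\prod_\tau\partial/\partial x_\tau$ is a norm form, so it has coefficients in $K$. Hence $\Omega_0^{-n}\prod_\tau\partial/\partial x_\tau$ is defined over $\kk$. By Lemma \ref{triv-lem} and \eqref{I-Theta},
$$c\,\Omega_0^{-nj}\Bigl(\prod_\tau b_\tau\Bigr)^{j/2}I\in\kk .$$
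Using Lemma \ref{norm-lem} and \eqref{b-eq}, we conclude that
$$\pi^n\,\Omega_0^{-n(2j+1)}\,|d_M|^{j}\,I^2$$
is a $p$-unit times a square in $\kk$. On the other hand, by \eqref{square} and Lemma \ref{local-lem}, $I^2$ equals
$$|d_M|^{1/2}\,(j!\,\pi^{j-1})^n\,L(\half,\chi)$$
up to a $p$-unit and the square of an element of $\kk^\times$. Combining the two statements proves the theorem. \qed

\end{document}
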